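\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\bB}{\mathbb B}
\newcommand{\tC}{\mathtt C}
\newcommand{\tD}{\mathtt D}
\newcommand{\tO}{\mathtt O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\sln}{\mathrm{SL}(n)}
\newcommand{\la}{\langle}
\newcommand{\rg}{\rangle}
\newcommand{\p}{\partial}
\newcommand{\ve}{\varepsilon}
\newcommand{\ol}{\overline}

\title[Non-local regularity of optimal transport]{Non-local regularity of optimal transport and stability of convex cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

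\begin{abstract}
We show that $C^{1,1}$-regularity of an optimal transport potential at a boundary point is not determined by the geometry of the domains near that point. In every dimension $n\ge3$, a single pair of polyhedral cones carries both the identity map and the germ of a non-Lipschitz optimal map between polytopes. This answers a question of Collins--Firester--Tong and disproves their conjectural correspondence between regularity and stability. We also find an open set of stable pairs of cones in $\R^3$ on which the transport problem has no local solution. In the positive direction, we prove for polyhedral cones that polystability implies $C^{1,1}$-regularity, with no assumption on the automorphism group.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We study the boundary points at which an optimal transport map between convex domains is Lipschitz. Let $\Omega,\Omega'\subset\R^n$ be bounded convex domains of equal volume. The optimal map between their Lebesgue measures, for the quadratic cost, is the gradient $T=\nabla u$ of a convex function \cite{Brenier}. By Caffarelli \cite{Caf1,Caf2}, $u$ is a smooth solution of
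\begin{equation}\label{OT}\tag{OT}
\det D^2u=1,\qquad \nabla u(\Omega)=\Omega',
\end{equation}
and $T$ extends to a bi-H\"older homeomorphism of the closures. More is known at the boundary:
\begin{itemize}
\item $u\in C^{1,1-\ve}(\ol\Omega)\cap W^{2,p}(\Omega)$ for all $\ve>0$ and $p<\infty$, by Savin--Yu \cite{SY} when $n=2$ and by Collins--Tong \cite{CT} in general;
\item $u\in C^{2,\alpha}(\ol\Omega)$ when the boundaries are regular enough \cite{Caf2,Urbas,CLW,CT};
\item $C^{1,1}$-regularity can fail at corners \cite{JMPS}, and for planar polygons the tangent cones decide whether it does \cite{CT}.
\end{itemize}

Suppose that $0\in\p\Omega\cap\p\Omega'$, $u(0)=0$ and $T(0)=0$, and let $(\tC,\tC')$ be the tangent cones at the origin. We say that $u$ is \textbf{$C^{1,1}$ at $0$} if $u$ is comparable to $|x|^2$. By the monotonicity formula of \cite{CT}, the affine blow-ups of $u$ solve
\begin{equation}\label{HOT}\tag{HOT}
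\det D^2\varphi=1,\qquad \varphi(tX)=t^2\varphi(X),\qquad \nabla\varphi(\tC_\infty)=\tC'_\infty
\end{equation}
on a pair $(\tC_\infty,\tC_\infty')$ in the closure of the $\sln$-orbit of $(\tC,\tC')$. Collins--Firester--Tong \cite{CFT} call $(\tC,\tC')$ \textbf{OT-separable} if every pair in this closure which carries a solution of \eqref{HOT} lies in the orbit itself. They prove that OT-separability implies $C^{1,1}$-regularity when the orbit is locally closed and the automorphism group of the pair is compact. They ask whether the geometry of the domains always decides regularity \cite[Question 1.1]{CFT}, and they propose a local answer in terms of stability.

Their proposal uses a moment map $\mu_\psi\in\mathfrak{sl}(n)^*$, attached to any positive, convex, $2$-homogeneous $\psi$ with $\nabla\psi(\tC)=\tC'$; see \eqref{eq:mu}. A positively aligned pair is \textbf{M-semistable} if the closure of its orbit contains a pair on which some $\mu_\psi$ vanishes. It is \textbf{M-polystable} if, in addition, its orbit is closed among M-semistable pairs, and \textbf{M-stable} if its automorphism group is also compact. A \textbf{local solution} is a convex solution of $\det D^2u=1$ whose gradient fixes $0$ and is a homeomorphism between relative neighborhoods of $0$ in $\ol\tC$ and $\ol{\tC'}$. For domains which are conical near the origin, their conjecture reads as follows.

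\begin{conj}[{\cite[Conjecture 8.3]{CFT}}]\label{conj}
Suppose the orbit of $(\tC,\tC')$ is locally closed.
\begin{itemize}
\item[(A)] A local solution exists if and only if the pair is M-semistable.
\item[(B)] An M-semistable pair has an M-polystable degeneration.
\item[(C)] The pair carries a solution of \eqref{HOT} if and only if it is M-polystable.
\item[(D)] A local solution and its Legendre transform are $C^{1,1}$ at $0$ if and only if the pair is M-polystable. In this case the blow-up is unique.
\end{itemize}
\end{conj}

It is suggested in \cite{CFT} that regularity might be non-local for wild cones, whose orbits are not locally closed. Polyhedral cones do have locally closed orbits \cite[Proposition 2.8]{CFT}. Our first result shows that regularity is non-local already for the cone over a quadrilateral.

\begin{theorem}\label{thm:nonlocal}
Let $n\geq3$ and $\tC=\{x\in\R^n_{>0}:x_2<x_1+x_3\}$. There is a continuous family of pairs of convex polytopes $(\Omega_\lambda,\Omega'_\lambda)$, $\lambda\ge1$, all coinciding with $(\tC,\tC)$ near the origin, whose optimal maps fix the origin and satisfy:
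\begin{itemize}
\item[$(i)$] $T_1$ is the identity;
\item[$(ii)$] $\limsup_{x\to0}|T_\lambda(x)|/|x|=\infty$ for all large $\lambda$.
\end{itemize}
The pair $(\tC,\tC)$ is not M-polystable.
\end{theorem}

Thus no condition on the germs of the domains, whether a stability condition or any other, characterizes $C^{1,1}$-regularity. In particular the ``only if'' assertions in (C) and (D) are false. By the planar result of \cite{CT}, the restriction $n\ge3$ is sharp for polytopes.

The proof uses the density of $u$, a volume ratio which increases as the scale decreases. The pair $(\tC,\tC)$ degenerates to a pair of orthants, and the density of the orthants exceeds that of every homogeneous map on $(\tC,\tC)$ by a definite amount. We choose the polytopes so that the volume ratio at unit scale is already above all of these values.

The ``if'' assertions in (A) and (C) fail as well, and they do so on an open set.

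\begin{theorem}\label{thm:stable}
Let $\cL\subset\R^3$ be the Lorentz cone. There is a non-empty $C^4$-open set of cones $\tC'$ such that $(\cL,\tC')$ has a locally closed orbit and is M-stable, but admits neither a solution of \eqref{HOT} nor a local solution.
\end{theorem}

Here the zero of the moment map is attained at a $C^2$ function with positive definite Hessian. So the failure does not come from allowing rough functions in the definition of stability. In Section \ref{sec:plane} we show that (A) also fails for a pair of planar cones.

Our last result proves, for polyhedral cones, the implication of Conjecture \ref{conj} which yields regularity.

\begin{theorem}\label{thm:poly}
Let $u$ solve \eqref{OT} with $u(0)=0$ and $T(0)=0$, and suppose that $\Omega,\Omega'$ coincide near $0$ with polyhedral cones $\tC,\tC'$. Then $u$ is $C^{1,1}$ at $0$ if and only if every blow-up of $u$ is defined on a pair $\sln$-equivalent to $(\tC,\tC')$.

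In particular, if $(\tC,\tC')$ is M-polystable, or merely OT-separable, then $u$ and $u^*$ are $C^{1,1}$ at $0$. Moreover, \textup{(B)} holds for all polyhedral pairs.
\end{theorem}

The difficulty is that the sections of $u$ could drift to infinity along the automorphism group while the cones stay fixed. It is conjectured in \cite[\S2.2]{CFT} that this never happens, and we prove it for polyhedral cones. Whenever a homogeneous map exists, the group is non-compact at every boundary point of a polytope other than a vertex, and also at vertices where the pair is a product. We rule out the drift by a Pogorelov estimate for minors of the Hessian which holds up to the corners.

Taken together, Theorems \ref{thm:nonlocal} and \ref{thm:poly} say that for polytopes a singularity is always caused by a non-trivial degeneration of the cones, but whether the degeneration occurs can depend on the domains far from the point. We do not treat the uniqueness assertion in (D), nor Theorem \ref{thm:poly} for general cones.

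\subsection{Outline}
Section \ref{sec:prelim} recalls the blow-up theory and the moment map. Sections \ref{sec:nonlocal}, \ref{sec:stable} and \ref{sec:poly} prove Theorems \ref{thm:nonlocal}, \ref{thm:stable} and \ref{thm:poly}. These three sections are independent of one another.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
\begin{itemize}
\item Cones are non-empty, open and convex, with vertex at $0$. They converge in the local Hausdorff sense. A cone is pointed if its closure contains no line. The closed dual cone is $\tC^\vee=\{Y:\la X,Y\rg\ge0\text{ for all }X\in\tC\}$.
\item The group $\sln$ acts by $g\cdot(\tC,\tC')=(g\tC,g^{-T}\tC')$.
\item A pair is positively aligned if each non-zero vector in the closure of either cone pairs positively with some vector of the other \cite[Lemma 2.6]{CFT}. This is an open condition.
\item We write $\nu,\nu'$ for the inner unit normals of $\tC,\tC'$, and $\bB$ for the unit ball. The polar of $E$ is $E^\circ$, and $a\asymp b$ means $C^{-1}b\le a\le Cb$.
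\item As in \cite{CFT}, a solution of \eqref{HOT} on $(\tC,\tC')$ is convex and comparable to $|X|^2$. Its Legendre transform is $\varphi^*(Y)=\sup_{X\in\tC}(\la X,Y\rg-\varphi(X))$.
\end{itemize}

Let $\varphi$ solve \eqref{HOT}. Euler's identity gives $\varphi^*(\nabla\varphi(X))=\varphi(X)$. Hence $\nabla\varphi$ is the optimal map between the bounded convex sets
\[
K=\{X\in\tC:\varphi<\tfrac12\},\qquad K'=\{Y\in\tC':\varphi^*<\tfrac12\}.
\]
The \textbf{density} of $\varphi$ is $\Theta(\varphi)=|K|=|K'|$. By homogeneity $\la X,Y\rg\le2\sqrt{\varphi(X)\varphi^*(Y)}$, with equality when $Y$ is a positive multiple of $\nabla\varphi(X)$. So on $\ol\tC$ and $\ol{\tC'}$ respectively,
\begin{equation}\label{eq:polar}
\sqrt{2\varphi(X)}=\sup_{Y\in K'}\la X,Y\rg,\qquad \sqrt{2\varphi^*(Y)}=\sup_{X\in K}\la X,Y\rg .
\end{equation}

\subsection{Sections and blow-ups}
Let $u$ solve \eqref{OT}. For $z\in\ol\Omega$ put
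\[
S_h(z)=\{x\in\ol\Omega:u(x)-u(z)-\la x-z,T(z)\rg\le h\}.
\]
We use the theory of centered sections \cite{Caf2,JS} in the following form. It follows from \cite[Proposition 2.3]{CT} by taking for $E$ the John ellipsoid of a centered section of height $Ch$.

\begin{prop}\label{prop:sections}
There is $C=C(n)$ such that for each $z\in\ol\Omega$ and $h>0$, some ellipsoid $E$ centered at $0$ satisfies
\[
(z+C^{-1}E)\cap\ol\Omega\subset S_h(z)\subset z+CE,\qquad T(S_h(z))\subset T(z)+ChE^\circ .
\]
In particular $|S_h(z)|^2=|S_h(z)|\,|T(S_h(z))|\le C'(n)h^n$.
\end{prop}

\begin{theorem}[{Collins--Tong \cite[Theorems 3.1 and 4.1]{CT}}]\label{thm:CT}
Suppose that $u(0)=0$, $T(0)=0$, and that $\Omega,\Omega'$ coincide with cones $\tC,\tC'$ near $0$.
\begin{itemize}
\item[$(i)$] The function $r^{-n}|\{x\in\Omega:\la x,T(x)\rg\le r^2\}|$ is non-increasing on $(0,\infty)$. Let $\Theta(u)$ be its limit as $r\to0$.
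\item[$(ii)$] For small $r$ there are $g_r\in\sln$ such that, with $C$ independent of $r$,
\[
\Omega\cap C^{-1}rg_r^{-1}\bB\subset S_{r^2}(0)\subset Crg_r^{-1}\bB .
\]
Every sequence $r_j\to0$ has a subsequence along which $g_{r_j}\cdot(\tC,\tC')$ converges to a pair $(\tC_\infty,\tC_\infty')$, and $r_j^{-2}u(r_jg_{r_j}^{-1}X)$ converges in $C^\infty_{\rm loc}(\tC_\infty)$ to a solution $\varphi$ of \eqref{HOT} on this pair. Moreover $\Theta(\varphi)=\Theta(u)$.
\end{itemize}
\end{theorem}

These limits are the \textbf{blow-ups} of $u$. If the $g_r$ are bounded, then $u\asymp|x|^2$. Conversely, if $u=O(|x|^2)$, then $\tC\cap c\bB\subset Cg_r^{-1}\bB$, so the $g_r$ are bounded. Therefore
\begin{equation}\label{eq:round}
u\text{ is }C^{1,1}\text{ at }0\iff u=O(|x|^2)\iff g_r\text{ is bounded as }r\to0 .
\end{equation}

\subsection{The moment map}
For $\psi$ as in the introduction and a matrix $A$, set
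\begin{equation}\label{eq:mu}
\mu_\psi(A)=\int_{\p\tC}\la AX,\nu\rg e^{-\psi}\,d\sigma-\int_{\p\tC'}\la\nu',A^TY\rg e^{-\psi^*}\,d\sigma .
\end{equation}
By homogeneity, this is a non-zero dimensional constant times the moment map of \cite[\S7.2]{CFT}.

\begin{lem}[{\cite[Lemma 7.6]{CFT}}]\label{lem:flux}
If $\varphi$ solves \eqref{HOT}, then $\mu_\varphi(A)=0$ for every matrix $A$.
\end{lem}
\begin{proof}
The divergences of $e^{-\varphi}AX$ and $e^{-\varphi^*}A^TY$ are
\[
(\operatorname{tr}A-\la AX,\nabla\varphi\rg)e^{-\varphi}\qquad\text{and}\qquad(\operatorname{tr}A-\la A\nabla\varphi^*,Y\rg)e^{-\varphi^*}.
\]
The volume preserving substitution $Y=\nabla\varphi(X)$ shows that they have the same integral. Now apply the divergence theorem.
\end{proof}

\section{Non-locality}\label{sec:nonlocal}

In this section $\tO=\R^3_{>0}$ and $\tC=\{x\in\tO:x_2<x_1+x_3\}$. The identity map of $\tO$ has density $|\tO\cap\bB|=\pi/6$. We first show that homogeneous maps on $(\tC,\tC)$ stay away from this value.

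\begin{prop}\label{prop:gap}
There is $\delta>0$ such that every solution $\varphi$ of \eqref{HOT} on $(\tC,\tC)$ has $\Theta(\varphi)\le\pi/6-\delta$.
\end{prop}
\begin{proof}
Since $\pi/6>1/2$, we may assume $\Theta=\Theta(\varphi)\ge1/2$. All constants below are absolute. Let
\[
\ell_i=\sup_Kx_i,\qquad m_i=\sup_{K'}y_i .
\]
On $K\times K'$ all coordinates are positive and $\la x,y\rg\le1$, so $\ell_im_i\le1$. Also $\ell_1\ell_2\ell_3\geq\Theta$ and $m_1m_2m_3\ge\Theta$. It follows that
\begin{equation}\label{eq:box}
\ell_im_i\asymp1,\qquad \ell_1\ell_2\ell_3\asymp1 .
\end{equation}
By \eqref{eq:polar}, we have $\varphi\asymp(\sum m_ix_i)^2$ and $\varphi^*\asymp(\sum\ell_iy_i)^2$ on $\ol\tC$.

Apply Lemma \ref{lem:flux} to $A=\operatorname{diag}(1,0,0)$ and to $A=\operatorname{diag}(0,0,1)$. The three facets of $\tC$ lying in coordinate planes contribute nothing. The fourth facet is $F=\{(s,s+t,t):s,t>0\}$, and on it $\nu\,d\sigma=(1,-1,1)\,ds\,dt$. Thus
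\begin{equation}\label{eq:twoflux}
\int_Fs\,e^{-\varphi}\,ds\,dt=\int_Fs\,e^{-\varphi^*}ds\,dt,\qquad \int_Ft\,e^{-\varphi}\,ds\,dt=\int_Ft\,e^{-\varphi^*}ds\,dt .
\end{equation}
On $F$ we have $\varphi\asymp(ps+qt)^2$ and $\varphi^*\asymp(p's+q't)^2$, where
\[
p=m_1+m_2,\quad q=m_2+m_3,\quad p'=\ell_1+\ell_2,\quad q'=\ell_2+\ell_3 .
\]
So \eqref{eq:twoflux} gives $p^2q\asymp p'^2q'$ and $pq^2\asymp p'q'^2$. Hence $p\asymp p'$ and $q\asymp q'$. On the other hand, \eqref{eq:box} gives $p\asymp p'/(\ell_1\ell_2)$ and $q\asymp q'/(\ell_2\ell_3)$. Therefore $\ell_1\ell_2$, $\ell_2\ell_3$ and $\ell_1\ell_2\ell_3$ are all comparable to $1$. We conclude that $\ell_i\asymp m_i\asymp1$ for every $i$.

Let $\widehat K=\tO\cap(K')^\circ$. This set contains $K$. It also contains $\{x\in\tO\setminus\tC:\sum m_ix_i<1\}$, whose volume is at least some $c>0$. Let $B$ be the convex hull of the eight images of $K'$ under changes of sign of the coordinates. Then $B=-B$, $|B|\ge8|K'|$ and $|B^\circ|=8|\widehat K|$. The Blaschke--Santal\'o inequality $|B||B^\circ|\le|\bB|^2$ (see \cite{Schneider}) yields
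\[
\Theta(\Theta+c)\le|K'||\widehat K|\le(\pi/6)^2 . \qedhere
\]
\end{proof}

\begin{cor}\label{cor:sing}
Let $\Omega,\Omega'\subset\tC$ be bounded convex domains of equal volume which coincide with $\tC$ near $0$. Then $T(0)=0$. If moreover $\la x,y\rg\le1$ on $\Omega\times\Omega'$ and $|\Omega|>\pi/6-\delta$, then $T$ is not Lipschitz at $0$.
\end{cor}
\begin{proof}
Let $x_0=T^{-1}(0)$. If $x_0\ne0$, strict convexity gives $0<\la x_0,T(x_0)-T(0)\rg=-\la x_0,T(0)\rg$. This is impossible because $x_0,T(0)\in\ol\tO$. So $T(0)=0$.

Under the further hypotheses, the quantity in Theorem \ref{thm:CT}$(i)$ equals $|\Omega|$ at $r=1$. Hence $\Theta(u)>\pi/6-\delta$. If $|T(x)|=O(|x|)$, then the $g_r$ are bounded by \eqref{eq:round}. A blow-up then gives, after a unimodular change of variables, a solution of \eqref{HOT} on $(\tC,\tC)$ with density $\Theta(u)$. This contradicts Proposition \ref{prop:gap}.
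\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nonlocal}]
First let $n=3$. Choose a convex polytope $P\subset\tO\cap\bB$ which coincides with $\tO$ near $0$, is invariant under $x_1\leftrightarrow x_3$, and has $|P|>\pi/6-\delta$. Put
\[
D_\lambda=\operatorname{diag}(\lambda,1,\lambda^{-1}),\qquad\Omega_\lambda=\tC\cap D_\lambda P,\qquad\Omega'_\lambda=\tC\cap D_\lambda^{-1}P .
\]
The two polytopes are exchanged by $x_1\leftrightarrow x_3$, so they have the same volume. They are equal when $\lambda=1$, which gives $(i)$. On $\Omega_\lambda\times\Omega_\lambda'$ we have $\la x,y\rg=\la D_\lambda^{-1}x,D_\lambda y\rg\le1$. As $\lambda\to\infty$, both cones
\[
D_\lambda^{\mp1}\tC=\{x\in\tO:x_2<\lambda^{\pm1}x_1+\lambda^{\mp1}x_3\}
\]
converge to $\tO$. Hence $|\Omega_\lambda|=|D_\lambda^{-1}\tC\cap P|\to|P|$, and Corollary \ref{cor:sing} gives $(ii)$.

For $n>3$, multiply both polytopes by $(0,1)^{n-3}$. The optimal map is the product of $T_\lambda$ with the identity.

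Finally, $(\tC,\tC)$ degenerates to a pair of orthants. That pair is M-semistable by Lemma \ref{lem:flux}. It is not in the orbit of $(\tC,\tC)$, since $\tC$ has $n+1$ facets. So $(\tC,\tC)$ is not M-polystable.
\end{proof}

\section{Stable pairs without solutions}\label{sec:stable}

We work in a family of pairs which do not degenerate. In this family solvability of \eqref{HOT} is a closed condition, while every solvable pair has a neighborhood of M-stable pairs. The two conditions must then differ near the boundary of the solvable set.

\subsection{Transversal pairs}
Call a pair of pointed cones \textbf{transversal} if $\la X,Y\rg>0$ for all non-zero $X\in\ol\tC\cap\tC'^\vee$ and $Y\in\ol{\tC'}\cap\tC^\vee$. This is the hypothesis on supporting hyperplanes in \cite[Theorem 1.3]{CFT}. We need a version of the resulting compactness which is uniform in the pair.

A pair is \textbf{$\kappa$-aligned} for a Euclidean norm $\|\cdot\|$, with dual norm $\|\cdot\|_*$, if
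\[
\sup\{\la X,Y\rg:X\in\ol\tC,\ \|X\|\le\kappa\}\ge\|Y\|_*\qquad\text{for all }Y\in\ol{\tC'},
\]
and the same holds with the two cones and the two norms exchanged.

\begin{lem}\label{lem:trans}
Suppose $(\tC_j,\tC_j')$ converges to a transversal pair $(\tC,\tC')$ and is $\kappa$-aligned for the norm $\|X\|_j=|B_jX|$, where $B_j$ is symmetric and positive definite. Then $\|B_j\|\|B_j^{-1}\|$ is bounded.
\end{lem}
\begin{proof}
We claim that every vector $Z$ can be written as
\begin{equation}\label{eq:decomp}
Z=Z'-X,\qquad Z'\in\tC_j'^\vee,\quad X\in\ol{\tC_j},\quad\|X\|_j\le\kappa\|Z\|_j .
\end{equation}
Indeed, such differences form a closed convex set. If $Z$ lies outside it, some $Y$ makes $\la Z,Y\rg$ smaller than the infimum of $\la\cdot,Y\rg$ on the set. This infimum is then finite, so $Y\in\ol{\tC_j'}$. By alignment the infimum is at most $-\|Z\|_j\|Y\|_{j*}$, a contradiction.

Suppose the lemma fails. After passing to a subsequence, $S_j=B_j^{-1}/\|B_j^{-1}\|\to S$ and $B_j/\|B_j\|\to S'$, with $S'S=0$. The images $W,W'$ of $S,S'$ are non-zero and orthogonal. Apply \eqref{eq:decomp} to $Z=S_jZ_0$ for a fixed $Z_0$. Then $X=S_j\xi_j$ with $|\xi_j|\le\kappa|Z_0|$. Passing to the limit gives
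\[
W=(W\cap\tC'^\vee)-(W\cap\ol\tC).
\]
The cone $\tC'^\vee$ contains no line, so there is a non-zero $Z\in W\cap\ol\tC$. Write $Z=Z'-X$ accordingly. Then $Z'=Z+X$ lies in $W\cap\ol\tC\cap\tC'^\vee$, and it is non-zero because $\tC$ is pointed. In the same way $W'\cap\ol{\tC'}\cap\tC^\vee$ contains a non-zero vector. These two vectors are orthogonal, which contradicts transversality.
\end{proof}

\begin{cor}\label{cor:trans}
Let $(\tC,\tC')$ be transversal and positively aligned.
\begin{itemize}
\item[$(i)$] Its orbit is closed among positively aligned pairs, and its automorphism group is compact.
\item[$(ii)$] If it is a limit of pairs carrying solutions of \eqref{HOT}, then it carries one.
\end{itemize}
\end{cor}
\begin{proof}
Suppose $g_j\cdot(\tC,\tC')$ converges to a positively aligned pair. Then for large $j$ these pairs are $\kappa$-aligned for the standard norm, with $\kappa$ fixed. So $(\tC,\tC')$ is $\kappa$-aligned for $|g_jX|$, and the $g_j$ are bounded by Lemma \ref{lem:trans}. This proves $(i)$.

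Let $\varphi_j$ solve \eqref{HOT} on $(\tC_j,\tC_j')\to(\tC,\tC')$. Apply Proposition \ref{prop:sections} to $(K_j,K_j')$, with $z=0$ and $h$ small. By homogeneity we obtain a Euclidean norm with $\varphi_j\asymp\|X\|_j^2$ on $\tC_j$ and $\varphi_j^*\asymp\|Y\|_{j*}^2$ on $\tC_j'$, where the constants are dimensional. For $Y=\nabla\varphi_j(X)$ we then have
\[
\la X,Y\rg=2\varphi_j(X)=2\varphi_j^*(Y)\ge c\|X\|_j\|Y\|_{j*}.
\]
So the pairs are uniformly aligned for these norms. By Lemma \ref{lem:trans}, $\varphi_j\asymp\lambda_j|X|^2$ and $\varphi_j^*\asymp\lambda_j^{-1}|Y|^2$ for some $\lambda_j>0$. The identity $|K_j|=|K_j'|$ forces $\lambda_j\asymp1$. A subsequence of the $\varphi_j$ therefore converges. Its limit solves \eqref{HOT}, by the stability of optimal maps and \cite{Caf1}.
\end{proof}

\subsection{Openness of semistability}
Now let $n=3$ and $\cL=\{X_3>|(X_1,X_2)|\}$, so that $\cL^\vee=\ol\cL$. Let $\cU\subset C^4(\mathbb S^1)$ be the open set of functions $f$ with $\|f\|_{C^4}<1/10$ and exactly two zeros, both simple. For $f\in\cU$ let $\tC'_f$ be the cone over $\Sigma_f\times\{1\}$, where in polar coordinates
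\[
\Sigma_f=\{(\varrho,\omega):\varrho<1+f(\omega)\}.
\]
The set $\Sigma_f$ is strictly convex, and its boundary crosses the unit circle transversally. So $(\cL,\tC'_f)$ is transversal and positively aligned.

\begin{lem}\label{lem:C2}
A solution $\varphi$ of \eqref{HOT} on $(\cL,\tC_f')$ lies in $C^{2,\gamma}_{\rm loc}(\ol\cL\setminus\{0\})$ for some $\gamma>0$, and $D^2\varphi>0$ there.
\end{lem}
\begin{proof}
We pass to the link, as in \cite[\S2.3]{CFT}. On the unit disc $P$, let $v(x)=\sqrt{2\varphi(x,1)}$ and let $v^*(p)=\sup_P(\la x,p\rg-v(x))$. The equation becomes $\det D^2v=v^{-4}$. The surface $\{\varphi^*=\frac12\}$ is the graph $\{(p,-v^*(p))\}$. If $\rho$ is the gauge function of $\Sigma_f$, the boundary condition becomes
\[
\nabla v(P)=G:=\{v^*+\rho<0\}.
\]
The set $G$ is bounded and convex, and it contains $0$. Thus $\nabla v$ is an optimal map between convex domains, with positive Lipschitz densities. By \cite{Caf2}, $v^*\in C^{1,\alpha}_{\rm loc}(\R^2)$. The convex function $v^*+\rho$ has non-zero gradient on $\p G$, so $\p G$ is $C^{1,\alpha}$.

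For convex $C^{1,\alpha}$ domains and positive H\"older densities, the potential is $C^{2,\gamma}$ up to the boundary \cite[Theorem 1.2]{CT}. Hence $v\in C^{2,\gamma}(\ol P)$. Positivity of $D^2\varphi$ follows from the equation.
\end{proof}

The moment map need not be a submersion at a solution of \eqref{HOT}. We reach the missing directions by second order variations, as in the second order open mapping theorems of control theory \cite[Chapter 20]{AS}.

\begin{prop}\label{prop:open}
Suppose $f_*\in\cU$ and that $\varphi$ solves \eqref{HOT} on $(\cL,\tC'_{f_*})$. For every $f$ close to $f_*$ there is a $2$-homogeneous $\psi\in C^2(\ol\cL\setminus\{0\})$ with $D^2\psi>0$, $\nabla\psi(\cL)=\tC'_f$ and $\mu_\psi=0$.
\end{prop}
\begin{proof}
Let $\Gamma=\p\cL\cap\{X_3=1\}$. We identify smooth functions $\chi$ on $\Gamma$ with $2$-homogeneous functions on $\p\cL$, and extend them smoothly and homogeneously to $\ol\cL\setminus\{0\}$ by a fixed linear operator.

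\smallskip\noindent\textbf{Step 1: prescribing boundary values.}
Differentiating the boundary condition shows that $D^2\varphi\,\nu'$ is parallel to $\nu$. Hence $\la\nu',\nu\rg\ne0$. Let $\chi$ be small in $C^3$ and let $f$ be close to $f_*$. By the implicit function theorem there is a function $b$, small in $C^{1,\gamma}(\Gamma)$, such that
\[
\nabla\varphi+\nabla\chi+b\nu\in\p\tC_f'\qquad\text{on }\Gamma .
\]
Choose a $2$-homogeneous $\xi$, small in $C^{2,\gamma}$ on the link, with $\xi=0$ and $\nabla\xi=b\nu$ on $\Gamma$. Then $\psi=\varphi+\chi+\xi$ has positive definite Hessian. Its gradient is injective, is close to $\nabla\varphi$, and maps $\p\cL$ into $\p\tC_f'$. So $\nabla\psi(\cL)=\tC_f'$.

For $Y\in\p\tC'_f$, the supremum defining $\psi^*(Y)$ is attained on $\p\cL$. Thus
\begin{equation}\label{eq:bdyLeg}
\psi^*(Y)=\max_{X\in\p\cL}\bigl(\la X,Y\rg-\varphi(X)-\chi(X)\bigr).
\end{equation}
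It follows that $\mu(\chi,f):=\mu_\psi\in\mathfrak{sl}(3)^*$ depends only on $(\chi,f)$, and depends on them continuously. We have $\mu(0,f_*)=0$.

\smallskip\noindent\textbf{Step 2: expansion at $f_*$.}
For $X\in\p\cL\setminus\{0\}$, let $Y=\nabla\varphi(X)$, and let $J$ be the Jacobian of $\nabla\varphi:\p\cL\to\p\tC'_{f_*}$. Define $a(X),a'(X)\in\mathfrak{sl}(3)^*$ by
\[
a(X)(A)=\la AX,\nu\rg,\qquad a'(X)(A)=J(X)\la\nu',A^TY\rg .
\]
Replace $\chi$ by $t\chi$ in \eqref{eq:bdyLeg}. At $t=0$ the maximum is unique and non-degenerate, so
\[
\psi^*(Y)=\varphi(X)-t\chi(X)+\tfrac12t^2|d\chi|^2+o(t^2).
\]
Here $|d\chi|$ is taken in the metric induced on $\p\cL$ by $D^2\varphi$. With $dm=e^{-\varphi}d\sigma$ on $\p\cL$, we obtain
\begin{equation}\label{eq:expand}
\mu(t\chi,f_*)=-t\int(a+a')\chi\,dm+\frac{t^2}2\int\bigl[(a-a')\chi^2+a'|d\chi|^2\bigr]dm+o(t^2).
\end{equation}

We claim that the vectors $\pm(a+a')(X)$ and $a'(X)$, for $X\in\Gamma$, generate $\mathfrak{sl}(3)^*$ as a convex cone. Suppose they are all non-negative on some $A\in\mathfrak{sl}(3)$. Then $a(A)=-a'(A)\le0$. Since $\mu_\varphi(A)=\int(a-a')(A)\,dm$ vanishes, we get $a(A)=a'(A)=0$. So $e^{tA}$ is a group of automorphisms of the pair, and it is bounded by Corollary \ref{cor:trans}. The group $e^{-tA^T}\subset\mathrm{SO}(2,1)$ fixes the two rays of $\p\cL\cap\p\tC'_{f_*}$. A non-trivial bounded one-parameter subgroup of $\mathrm{SO}(2,1)$ fixes no ray of $\p\cL$. Hence $A=0$, and the claim follows.

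\smallskip\noindent\textbf{Step 3: a degree argument.}
Choose finitely many non-zero vectors from Step 2 which generate $\mathfrak{sl}(3)^*$ as a convex cone. This property is open, so we may assume that they come from distinct points $X_1,\dots,X_N\in\Gamma$. Take disjoint short arcs around these points. We choose $\chi_i\neq0$ supported in the $i$-th arc as follows.
\begin{itemize}
\item For a vector $\pm(a+a')(X_i)$, take $\mp\chi_i\ge0$ and put $\tau_i(t)=t$.
\item For a vector $a'(X_i)$, impose the eight linear conditions $\int(a+a')\chi_i\,dm=0$ and put $\tau_i(t)=\sqrt t$.
\end{itemize}
By \eqref{eq:expand},
\[
\mu(\tau_i(t)\chi_i,f_*)=tv_i+o(t)\qquad\text{as }t\downarrow0 .
\]
As the arcs shrink, the direction of $v_i$ tends to that of the chosen vector. In the second case this uses the Poincar\'e inequality on a short arc, which makes $\int\chi_i^2\,dm$ negligible compared with $\int|d\chi_i|^2dm$. Fix the arcs so short that the $v_i$ generate $\mathfrak{sl}(3)^*$ as a convex cone.

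There are continuous, positively $1$-homogeneous functions $t_i\ge0$ on $\mathfrak{sl}(3)^*$ with $\sum t_i(z)v_i=z$. Put $\chi_z=\sum\tau_i(t_i(z))\chi_i$. For small $z$, the maximizer in \eqref{eq:bdyLeg} stays close to its position at $z=0$. The supports are disjoint, so the contributions of the $\chi_i$ to $\mu$ add. Thus
\[
\mu(\chi_z,f_*)=z+o(|z|).
\]
This map has degree one on a small sphere about $0$. So does $z\mapsto\mu(\chi_z,f)$ when $f$ is close to $f_*$, and this map therefore has a zero.
\end{proof}

\subsection{Proof of Theorem \ref{thm:stable}}
Let $\mathcal S\subset\cU$ be the set of $f$ for which $(\cL,\tC_f')$ carries a solution of \eqref{HOT}. It is closed in $\cU$ by Corollary \ref{cor:trans}. We construct a segment in $\cU$ with one end in $\mathcal S$ and the other outside it.

The function $(\cos\omega-\frac12)\cos\omega$ changes sign. So there is a polynomial $p$, positive on $[-1,1]$, such that
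\[
H(\omega)=(\cos\omega-\tfrac12)\,p(\cos\omega)
\]
has no first Fourier modes. We perturb the identity map of $\cL$, as in \cite[\S6]{CFT}. Write $\varphi=|X|^2(\frac12+w)$, where $w$ is a function on the spherical cap $\{\theta\le\pi/4\}$. The linearization of $\det D^2\varphi=1$ at $w=0$ is
\[
(\Delta_{\mathbb S^2}+6)w=0 .
\]
This equation has the positive solution $3\cos^2\theta-1$, whose normal derivative is non-zero. For $m\ge2$ it has smooth solutions $w_m(\theta)\cos m\omega$, with $w_m>0$ for small $\theta>0$ and
\[
(\sin\theta\,w_m')'=\sin\theta\,\Bigl(\frac{m^2}{\sin^2\theta}-6\Bigr)w_m .
\]
The last bracket is positive on the cap, so $w_m'(\pi/4)>0$. Hence some smooth solution $\dot w$ has $\p_\theta\dot w=H/2$ on the boundary.

The positive solution shows that the Dirichlet problem for $\Delta_{\mathbb S^2}+6$ on the cap is uniquely solvable. The implicit function theorem in $C^{6,\alpha}$ now gives solutions $w=\ve\dot w+O(\ve^2)$ of the nonlinear equation. The gradient of the corresponding $\varphi$ moves $\p\cL$ to the polar angle $\pi/4+\ve H/2+O(\ve^2)$. It therefore maps $\cL$ onto $\tC'_{f_0}$, where
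\[
f_0=\ve H+O(\ve^2)\quad\text{in }C^4.
\]
Let $f_1=\ve(\cos\omega-\frac12)$. For small $\ve$, the whole segment
\[
(1-s)f_0+sf_1=\ve(\cos\omega-\tfrac12)\bigl((1-s)p(\cos\omega)+s\bigr)+O(\ve^2),\qquad0\le s\le1,
\]
lies in $\cU$, and $f_0\in\mathcal S$.

To see that $f_1\notin\mathcal S$, let $AX=(X_3,0,X_1)$. This vector field is tangent to $\p\cL$, and $A=A^T$. It induces the field $\zeta=e_1-y_1y$ on the plane $\{Y_3=1\}$. On $\p\Sigma_{f_1}$ we have
\[
\zeta(\varrho-f_1)=(1-\varrho^2)\cos\omega+\frac{f_1'\sin\omega}{\varrho}=-\ve(1-\cos\omega+\cos^2\omega)+O(\ve^2)<0 .
\]
So $\la\nu',A^TY\rg$ has a strict sign on $\p\tC'_{f_1}\setminus\{0\}$. By Lemma \ref{lem:flux} there is no solution of \eqref{HOT}.

The segment therefore contains a boundary point $f_*\in\mathcal S$ of $\mathcal S$. By Proposition \ref{prop:open}, the pairs in a neighborhood of $f_*$ are M-semistable. By Corollary \ref{cor:trans}$(i)$ they are M-stable and have locally closed orbits. Removing $\mathcal S$ from this neighborhood leaves a non-empty open set.

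Finally, a local solution has a blow-up, which solves \eqref{HOT} on a pair in the closure of the orbit \cite[proof of Lemma 8.4]{CFT}. That pair is positively aligned, so it lies in the orbit. Hence there is no local solution when $f\notin\mathcal S$. \qed

\subsection{Dimension two}\label{sec:plane}
The following pair is case (f) in the classification of \cite[\S8.1]{CFT}, where it is listed as having a local solution.

\begin{prop}
Let $\tC=\R^2_{>0}$ and $\tC'=\{y_2>0,\ y_1>-by_2\}$, with $b>0$. The pair $(\tC,\tC')$ is M-semistable and has no local solution.
\end{prop}
\begin{proof}
The pair degenerates to two quadrants under diagonal matrices, so it is M-semistable. Let $u$ be a local solution and let $y=\nabla u$. Since $\nabla u$ preserves orientation, it maps $\{x_2=0\}$ into $\{y_2=0\}$, and $\{x_1=0\}$ into $\{y_1=-by_2\}$.

We use the partial Legendre transform. The function $z=x_1+iy_2$ is a homeomorphism onto a relative neighborhood of $0$ in the closed quadrant. The equation says that $\Phi=y_1+ix_2$ is holomorphic in $z$. The function $\Phi-\frac{2b}\pi z\log z$ is continuous and vanishes at $0$. It is real on the real axis and imaginary on the imaginary axis. By reflection it is holomorphic near $0$. Hence
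\[
u_1(x_1,0)=\tfrac{2b}\pi x_1\log x_1+O(x_1)<0
\]
for small $x_1>0$. This contradicts convexity, since $u_1(0)=0$.
\end{proof}

\section{Polyhedral cones}\label{sec:poly}

Let $u$ be as in Theorem \ref{thm:poly}, and write $y=T(x)$. Set
\[
\Delta=u^{ij}\p_i\p_j,\qquad\la\nabla f,\nabla g\rg_u=u^{ij}f_ig_j .
\]
Since $\det D^2u=1$, the matrix $u^{ij}$ is divergence free. Moreover $\Delta u=n$ and $\Delta y_i=0$.

Fix $h_0>0$ such that the domains coincide with the cones near $U_0=S_{h_0}(0)$ and near $T(U_0)$. Let $Z$ be the compact set of $x\in U_0$ such that $x$ lies in a face of $\tC$ of codimension at least two, or $T(x)$ lies in such a face of $\tC'$.

\subsection{The boundary}
We show that $u$ extends by reflection away from $Z$, and that $Z$ is removable.

\begin{lem}\label{lem:reflect}
Let $x\in(U_0\cap\p\tC)\setminus Z$, and let $\nu,\nu'$ be the normals at $x$ and $T(x)$. Then $\la\nu',\nu\rg>0$. Near $x$, the function $u$ has a smooth extension which is invariant under
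\[
RX=X-2\frac{\la X,\nu\rg}{\la\nu',\nu\rg}\,\nu' .
\]
Moreover, $D^2u(x)\nu'$ is a positive multiple of $\nu$.
\end{lem}
\begin{proof}
Suppose $\la\nu',\nu\rg\le0$. A blow-up at $x$ is a solution $\varphi$ of \eqref{HOT} on a pair of half-spaces whose normals $\nu_\infty,\nu_\infty'$ satisfy the same inequality. Then $-\nu_\infty'\in\ol{\tC_\infty}$, and
\[
2\varphi(-\nu_\infty')=-\la\nu_\infty',\nabla\varphi(-\nu'_\infty)\rg\le0 .
\]
This is impossible, so $\la\nu',\nu\rg>0$.

Near $x$ we have $\la\nu',\nabla u\rg=0$ on the facet and $\la\nu',\nabla u\rg>0$ inside. So the $R$-invariant extension is $C^1$ and convex, with injective, volume preserving gradient. It is a strictly convex Alexandrov solution of $\det D^2u=1$, and hence it is smooth. The last assertion follows by differentiating $\la\nu',\nabla u\rg=0$ along the facet.
\end{proof}

\begin{lem}\label{lem:cutoff}
For small $t>0$ there are functions $\eta_t:U_0\to[0,1]$, vanishing near $Z$ and locally Lipschitz on $U_0\setminus Z$, such that
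\[
|\{\eta_t<1\}|\le Ct,\qquad\int_{U_0}|\nabla\eta_t|_u^2\,dx\le C .
\]
\end{lem}
\begin{proof}
For $z\in\ol\Omega$ let $b_z(x)=\la x-z,T(x)-T(z)\rg$. By convexity $\{b_z<t\}\subset S_t(z)$, so this set has volume at most $Ct^{n/2}$. We have
\[
|\nabla b_z|_u^2\le2D^2u(x-z,x-z)+2(D^2u)^{-1}(y-T(z),y-T(z)).
\]
Along a ray $x=z+s\theta$, the function $b_z$ increases and $D^2u(x-z,x-z)\le s\,\p_sb_z$. If the ray leaves $\Omega\cap\{b_z<t\}$ at $s=s_0$, then $\int_0^{s_0}s^n\p_sb_z\,ds\le ts_0^n$. In polar coordinates this gives
\[
\int_{\{b_z<t\}}D^2u(x-z,x-z)\,dx\le nt\,|\{b_z<t\}| .
\]
The same argument in the variable $y$ bounds the second term. Therefore
\begin{equation}\label{eq:energy}
\int_{\{b_z<t\}}|\nabla b_z|_u^2\,dx\le Ct^{n/2+1}.
\end{equation}

Let $E$ be a subspace of dimension $n-2$, with orthogonal projection $\pi$. Suppose that points $z_i\in Z\cap E$ satisfy $b_{z_i}(z_j)\ge t$ for $i\ne j$. Following Minty \cite{Minty}, put $p_i=z_i+\pi T(z_i)\in E$. Then
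\[
|p_i-p_j|^2\ge4\la z_i-z_j,\pi T(z_i)-\pi T(z_j)\rg=4b_{z_i}(z_j)\ge4t .
\]
The $p_i$ are bounded, so there are at most $Ct^{-(n-2)/2}$ of them. For a maximal family, the sets $\{b_{z_i}<t\}$ cover $Z\cap E$. Exchanging $x$ and $y$ gives such a cover of $Z\cap T^{-1}(E)$. Thus $Z$ is covered by at most $Ct^{-(n-2)/2}$ sets $\{b_{z_i}<t\}$. Now take
\[
\eta_t=\min_i\min\{1,(b_{z_i}/t-1)_+\}
\]
and use the volume bound and \eqref{eq:energy}, with $2t$ in place of $t$.
\end{proof}

\subsection{A Pogorelov estimate for minors}
Call a splitting $\R^n=V_1\oplus V_2$ \textbf{adapted} if each facet normal $\nu$ of $\tC$ annihilates $V_1$ or $V_2$, and each facet normal $\nu'$ of $\tC'$ lies in $V_1$ or $V_2$. This means that the pair is a product. The proof below combines Pogorelov's test function \cite{Pog} with a superharmonic negative power of a determinant, in the spirit of Yuan \cite{Yuan}.

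\begin{prop}\label{prop:pog}
For an adapted splitting, $\det(D^2u|_{V_1})$ is bounded on $\Omega$ near $0$.
\end{prop}
\begin{proof}
We may assume that $V_1$ is spanned by $e_1,\dots,e_k$, with $0<k<n$, and that $V_2$ is spanned by the other basis vectors. Indices $a,b$ range over $1,\dots,k$, and $\alpha$ over $k+1,\dots,n$. Let $D=\det(u_{ab})$.

\smallskip\noindent\textbf{Step 1: $v=D^{-1/n}$ is superharmonic.}
At a given point, make a linear change of coordinates preserving $V_1$ so that $D^2u=\mathrm{Id}$ there. This multiplies $D$ and $\det D^2u$ by constants. Differentiating the equation gives
\[
\sum_iu_{iij}=0,\qquad\sum_iu_{iiaa}=\sum_{i,j}u_{aij}^2 .
\]
So $F=\log D$ satisfies
\[
\Delta F=\sum_{a,i,j}u_{aij}^2-\sum_{a,b,j}u_{abj}^2=\sum_{a,\alpha,j}u_{a\alpha j}^2\ge\sum_{a,\alpha}(u_{aa\alpha}^2+u_{a\alpha\alpha}^2).
\]
Also $F_\alpha=\sum_au_{aa\alpha}$ and $F_a=-\sum_\alpha u_{a\alpha\alpha}$. By Cauchy--Schwarz, $\Delta F\ge|\nabla F|_u^2/n$. This is the inequality $\Delta v\le0$.

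\smallskip\noindent\textbf{Step 2: a subsolution.}
Return to the fixed coordinates, and write $\bar y=(y_1,\dots,y_k,0,\dots,0)$. Let $\ell$ be the $V_1$-component of a point of $\tC$, chosen with $|\ell|\le1/4$. Then $\la\ell,\nu\rg>0$ for each facet normal $\nu$ not annihilating $V_1$. Choose $h<\min\{h_0,1\}$ so small that on $U=\{x\in\ol\Omega:u<h\}$ we have $|\bar y|\le1/4$, and $\la\ell+\bar y,\nu\rg\ge0$ for every facet normal $\nu$ of $\tC$. Put
\[
q=\tfrac12|\ell+\bar y|^2,\qquad\psi=(h-u)^2e^q,\qquad\tau=\sum_au_{aa}.
\]
Then $\Delta q=\tau$ and $|\nabla q|_u^2\le\tau/4$. Hence
\begin{align*}
e^{-q}\Delta\psi&=2|\nabla u|_u^2-4(h-u)\la\nabla u,\nabla q\rg_u-2n(h-u)+(h-u)^2(\tau+|\nabla q|^2_u)\\
&\ge(h-u)^2(\tau-|\nabla q|_u^2)-2n(h-u)\\
&\ge\tfrac12(h-u)^2\tau-2n(h-u).
\end{align*}
Let $\ve=1/(4ne)$ and $w=\ve\psi-v$. Where $w>0$, we have $D>(4n)^n(h-u)^{-2n}$. There $\tau\ge D^{1/k}\ge4n/(h-u)$, and so $\Delta w\ge0$.

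\smallskip\noindent\textbf{Step 3: the boundary condition.}
Let $x\in(U\cap\p\tC)\setminus Z$. Since $\la\nu',\nu\rg>0$, either $\nu'\in V_1$ or $\nu$ annihilates $V_1$. In both cases the reflection $R$ of Lemma \ref{lem:reflect} preserves $V_1$, with determinant $\pm1$ on it. So $u$ and $D$ are both $R$-invariant, and $\p_{\nu'}u=\p_{\nu'}D=0$ at $x$. Also
\[
\p_{\nu'}q=\la\ell+\bar y,D^2u\,\nu'\rg\ge0 .
\]
The inner conormal $u^{ij}\nu_j$ is a positive multiple of $\nu'$. Thus the inner conormal derivative of $w$ is non-negative.

\smallskip\noindent\textbf{Step 4: conclusion.}
We have $0\le w_+\le\ve\psi\le1$. The function $\eta_t^2w_+$ is Lipschitz, with compact support in $U\setminus Z$. By Steps 2 and 3, integration by parts gives $\int_U\la\nabla w,\nabla(\eta_t^2w_+)\rg_u\le0$. Lemma \ref{lem:cutoff} then yields
\[
\int_U\eta_t^2|\nabla w_+|_u^2\le2\int_U\eta_t|\nabla\eta_t|_u|\nabla w_+|_u\le C\Bigl(\int_{U\cap\{\eta_t<1\}}\eta_t^2|\nabla w_+|_u^2\Bigr)^{1/2}.
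\]
So the left side is bounded, and $\int_U|\nabla w_+|_u^2<\infty$ by Fatou's lemma. The right side therefore tends to $0$ as $t\to0$. It follows that $w_+$ is constant on $U\cap\Omega$. Since $\psi$ vanishes on $\{u=h\}$, this constant is zero. Hence $D\le(\ve\psi)^{-n}$ on $U\cap\Omega$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:poly}}
For a polyhedral pair, let $H(\tC,\tC')$ be the group of $a\in\sln$ such that every facet normal of $\tC$ is an eigenvector of $a^T$, and every facet normal of $\tC'$ is an eigenvector of $a$.

\begin{lem}\label{lem:orbit}
Let $(\tC,\tC')$ be polyhedral, and suppose that $g_j\cdot(\tC,\tC')\to(\tD,\tD')$. Then $\tD$ and $\tD'$ are polyhedral, with at most as many facets as $\tC$ and $\tC'$.

Suppose that the numbers of facets are equal and that $\dim H(\tD,\tD')\le\dim H(\tC,\tC')$. Then along a subsequence $g_j=k_ja_j$, where $k_j$ converges in $\sln$ and $a_j\in H(\tC,\tC')$. In this case the two pairs are $\sln$-equivalent.
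\end{lem}
\begin{proof}
Along a subsequence the unit facet normals converge. The limit cones are open and non-empty, so they are cut out by the limiting normals. This proves the first assertion.

Let $\xi$ be the tuple of normal lines of $(\tC,\tC')$. It is a point in a product of projective spaces, with stabilizer $H=H(\tC,\tC')$. If no facet is lost, then $\xi_\infty=\lim g_j\xi$ is the tuple of normal lines of $(\tD,\tD')$, in some order.

The orbit of $\xi$ is semialgebraic, so the other orbits in its closure have smaller dimension. By the hypothesis on stabilizers, $\xi_\infty$ lies in the orbit of $\xi$. An orbit of a real algebraic action is locally closed and homeomorphic to $\sln/H$ \cite[\S\S2.1, 3.1]{Zimmer}. Hence $g_jH$ converges in $\sln/H$, which gives the factorization. The pairs $a_j\cdot(\tC,\tC')$ differ only in the signs of their normals, so they take finitely many values. The last assertion follows.
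\end{proof}

If $u$ is $C^{1,1}$ at $0$, then by \eqref{eq:round} all of its blow-ups are defined on pairs equivalent to $(\tC,\tC')$.

Conversely, assume that all blow-ups have this property, and suppose that $\|g_{r_j}\|\to\infty$ for some $r_j\to0$. Pass to a subsequence which gives a blow-up. By Lemma \ref{lem:orbit} we may write $g_{r_j}=k_ja_j$, with $k_j$ convergent and $a_j\in H(\tC,\tC')$. The functions $r_j^{-2}u(r_ja_j^{-1}X)$ converge smoothly near some point to a solution of \eqref{HOT}. So there are points $x_j\in\Omega$, tending to $0$, such that
\begin{equation}\label{eq:nondeg}
D^2u(x_j)(e,e)\ge c\,|a_je|^2\qquad\text{for all }e\in\R^n .
\end{equation}

Let $L$ and $L'$ be the largest subspaces contained in $\ol\tC$ and $\ol{\tC'}$. The pair $(\tC,\tC')$ carries a solution of \eqref{HOT}. By the splitting theorem \cite[Theorem 7.2]{CFT}, $L$ and $L'$ pair perfectly. Thus $\R^n=L\oplus W$, where $W=(L')^\perp$.

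The space $L$ is the common kernel of the normals $\nu$, and $W$ is the span of the normals $\nu'$. So $a_j$ preserves $L$ and $W$, and it is diagonalizable on $W$. Each eigenspace in $W$ is spanned by some of the $\nu'$. After passing to a subsequence, the eigenspaces $W_1,\dots,W_m$ do not depend on $j$. Let $\lambda_{ij}$ be the eigenvalue of $a_j$ on $W_i$.

Each $\nu$ is an eigenvector of $a_j^T$, so it annihilates $L$ and all but one of the $W_i$. Therefore each $W_i$ is the first factor of an adapted splitting. The same is true of every line in $L$. Proposition \ref{prop:pog} now bounds $\det(D^2u(x_j)|_{W_i})$ for each $i$, and bounds $D^2u(x_j)(e,e)$ for $e$ in a basis of $L$. By \eqref{eq:nondeg}, the numbers $|\lambda_{ij}|$ and the maps $a_j|_L$ are bounded. So $a_j$ is bounded, a contradiction. By \eqref{eq:round}, $u$ is $C^{1,1}$ at $0$.

An M-polystable pair is OT-separable \cite[Lemma 8.7]{CFT}. For an OT-separable pair, every blow-up of $u$ or of $u^*$ is defined on an equivalent pair. This proves the second assertion of the theorem.

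It remains to prove (B). Let $(\tC,\tC')$ be polyhedral and M-semistable. Among the M-semistable pairs in the closure of its orbit, consider those with the fewest facets in total, and choose one of them for which $\dim H$ is largest. By Lemma \ref{lem:orbit}, every M-semistable limit of the orbit of the chosen pair lies in that orbit. So the chosen pair is M-polystable. \qed

\end{document}
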